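\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{pr}[tw]{Proposition}
\newtheorem{co}[tw]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\diam}{diam}

\title{Disjointness of polygonal billiards and horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the billiard flow in every polygon, with no condition on the angles, is disjoint from the horocycle flow of every ergodic probability preserving action of $\SL$, and from all its smooth time changes. In particular, it has no nontrivial common factor with an ergodic unipotent flow on a semisimple quotient, with a Teichm\"uller horocycle flow or with the earthquake flow.
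\end{abstract}

\section{Introduction}

Telling apart two systems of zero entropy is often difficult, even when their geometric origins are very different. The strongest standard form of non-isomorphism is \emph{disjointness} \cite{Fu67}, which means that product measure is the only joining. It can sometimes be deduced from mixing or spectral properties. One can also compare the numbers of distinguishable orbit segments of length $T$, which is what slow entropy does \cite{KT}.

In this paper we compare two basic families of parabolic flows in dimension three: billiard flows in polygons and horocycle flows. For \emph{rational} polygons the situation is understood. The billiard flow decomposes into translation flows, which are never mixing \cite{Ka} and are even disjoint from all mixing flows \cite{FL}. For \emph{irrational} polygons much less is known. Ergodicity \cite{KMS} and weak mixing \cite{CF} hold for a residual set of tables, and both properties were recently established for every irrational triangle \cite{O1,O2}. Numerical experiments suggest that irrational triangles can be mixing \cite{CP1}, so the argument for rational polygons is not expected to extend. Counting orbits does not settle the matter either. The classical horocycle flow has polynomial slow entropy $3$ \cite{KVW}, and the natural upper bound for a polygon is also $3$. To our knowledge it has not been decided whether a polygonal billiard flow can be isomorphic to a horocycle flow.

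We prove that it cannot, and that the two are always disjoint. Put $G=\SL$ and $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. By a \emph{horocycle flow} we mean the restriction to $(u_t)$ of an arbitrary ergodic action of $G$ on a standard probability space. Smooth time changes, which include the trivial one, are defined in Section~\ref{sec:horo}. Billiard flows and geodesic flows have unit speed and carry the normalized Liouville measure.

\begin{tw}\label{main}
The billiard flow in any polygon, and the geodesic flow on any compact flat surface with cone points, are disjoint from every smooth time change of every horocycle flow. The same holds for almost every ergodic component of these flows, with an exceptional set that does not depend on the horocycle flow or on the time change.
\end{tw}

By the Jacobson--Morozov theorem, this covers every ergodic unipotent flow on a finite volume quotient of a semisimple linear Lie group. It covers the horocycle flow on a stratum of translation surfaces, for any ergodic $G$-invariant probability measure. By Mirzakhani's conjugacy \cite{Mi} it also covers the earthquake flow.

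Theorem~\ref{main} follows from a general criterion. Informally, a flow has \emph{uniformly cubic growth} if most of its orbit segments of length $T$ fall into $CT^3$ bundles, where the width of the bundles tends to zero while $C$ stays fixed (Definition~\ref{def:cubic}).

\begin{tw}\label{crit}
A flow with uniformly cubic growth is disjoint from every smooth time change of every horocycle flow. The same holds for almost every ergodic component, with an exceptional set that does not depend on the horocycle flow or on the time change.
\end{tw}

The criterion is sharp: a horocycle flow on a compact quotient of $G$ satisfies the same bound if $C$ is allowed to depend on the width. The criterion also has consequences in discrete time.

\begin{co}\label{maps}
Let $(\psi_t)$ be a smooth time change of a horocycle flow and let $t>0$. Then $\psi_t$ is disjoint from the billiard map of any polygon, from the triangle map of Casati and Prosen \cite{CP2} with any parameters, and from any invertible piecewise isometry of a polytope of dimension at most three with finitely many polyhedral pieces.
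\end{co}

The shearing argument in Section~\ref{sec:shear} is due to Ratner \cite{Ra83,Ra87}. She proved that an ergodic joining of a classical horocycle flow with another flow is either the product or a finite extension of that flow. Later disjointness results for parabolic flows, such as \cite{KLU,DKW}, rest on a precise description of the shearing. Kanigowski and Solomko \cite{KS} distinguished special flows with the same order of orbit growth by comparing gradual shearing with separation at a discontinuity. Conditional measures along group orbits were combined with shearing by Lindenstrauss \cite{Li}. The new ingredient here is a count along the orbits of the lower triangular group. It works at the critical exponent and needs no geometric structure on the $G$-space. It also needs no information on what two billiard orbits do after a vertex has separated them.

\paragraph{Idea of the proof.}
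Nearby billiard orbits separate only at vertices, and until that moment they stay synchronized. So $CT^3$ bundles describe most orbits of length $T$ with a precision that improves as $T$ grows. Nearby horocycles, by contrast, slide along each other. To keep the sliding below $p$ up to time $T$, two points must differ by an element of a set of Haar measure about $p^2T^{-3}$.

Suppose a joining is not the product. Then two generic points with synchronized billiard coordinates cannot slide, since sliding would make the joining invariant under a shift of one coordinate. We use this twice. First, the billiard coordinate determines the transverse position within a piece of a $G$-orbit up to $k$ choices, for some finite $k$. Second, by Luzin's theorem, each bundle confines this position to $k$ sets of measure about $p^2T^{-3}$. All the bundles together then account for measure $O(kp^2)$. Since $k$ does not depend on $p$, this is a contradiction.

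\section{Basic definitions}

All flows are jointly Borel and preserve a probability measure. They act on Borel subsets of complete separable metric spaces, and the metric is denoted by $d$. We write $\lambda(F)$ for $\int F\,d\lambda$. A \emph{joining} of two flows is a measure on the product space which is invariant under the product flow and has the two given measures as marginals. Disjointness passes to factors, because a joining with a factor can be lifted.

\subsection{Horocycle flows and time changes}\label{sec:horo}

Let $G$ act ergodically on $(Y,\nu)$. By Moore's theorem \cite{Mo}, the flow $(u_t)$ is ergodic. By Varadarajan's theorem \cite{Va}, we may assume that $Y$ is an invariant Borel subset of a compact metric space $\overline Y$ on which $G$ acts continuously. For $h\in C(\overline Y)$ we then have
\begin{equation}\label{uc}
\sup_{y\in Y}|h(gy)-h(y)|\to0\qquad\text{as } g\to\mathrm{id}.
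\end{equation}

Let $\alpha\colon Y\to\R$ be a Borel function with
$$
0<a_-:=\inf\alpha\le a_+:=\sup\alpha<\infty,\qquad \nu(\alpha)=1.
$$
Assume that $\alpha$ is $C^2$ along $G$-orbits, with bounded first and second Lie derivatives. The \emph{smooth time change} $(\psi_t)$ given by $\alpha$ is defined by
$$
\psi_{\tau(y,t)}\,y=u_ty,\qquad \tau(y,t)=\int_0^t\alpha(u_sy)\,ds.
$$
It preserves the measure $\nu_\alpha=\alpha\nu$ and is ergodic.

Let $B\subset G$ be the group of matrices
$$
\gamma(q,r)=\begin{pmatrix}1/q&0\\ r&q\end{pmatrix},\qquad q>0,\ r\in\R,
$$
and let $m$ be a right Haar measure on $B$. It has a smooth density in the coordinates $(q,r)$. For $\gamma=\gamma(q,r)$ put $q_t=q-rt$ and $\gamma_t=\gamma(q_t,r)$. As long as $q_t>0$, multiplying the matrices gives
\begin{equation}\label{comm}
u_{\chi(t)}\gamma=\gamma_tu_t,\qquad\text{where}\quad \chi(t)=\frac{t}{q\,q_t},\quad \chi'(t)=q_t^{-2}.
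\end{equation}

\subsection{Flat surfaces and billiards}

Let $M$ be a compact flat surface with finitely many cone points of arbitrary angles. Its geodesic flow is defined for all times on an invariant subset $X$ of full Liouville measure in the unit tangent bundle of the regular part. We use the distance $d$ of the Riemannian metric that equals $dx_1^2+dx_2^2+d\theta^2$ in flat charts.

Gluing two copies of a polygon along corresponding sides produces such a surface. The billiard flow is a factor of its geodesic flow. The polygon need not be convex or simply connected.

\subsection{Uniformly cubic growth}

\begin{df}\label{def:cubic}
A flow $(\varphi_t)$ on $(X,\mu)$ has \emph{uniformly cubic growth} if for every $\delta>0$ there are a constant $C$, a bounded Borel function $c\colon X\to\R$ and, for every large $T$, a family $\mathcal A_T$ of at most $CT^3$ Borel subsets of $X$ such that:
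\begin{enumerate}[(i)]
\item the set $E_T=\{x:\varphi_{c(x)}x\in\bigcup\mathcal A_T\}$ satisfies $\mu(E_T)\ge1-\delta$;
\item $\displaystyle\max_{A\in\mathcal A_T}\ \sup_{0\le t\le T}\diam(\varphi_tA)\to0$ as $T\to\infty$.
\end{enumerate}
For a transformation we use the same definition, with $c=0$ and integer times.
\end{df}

The function $c$ moves a point to a cross-section. It does not depend on $T$.

\section{Main propositions}

The first subsection verifies Definition~\ref{def:cubic} for billiards. The second concerns joinings with horocycle flows and is independent of the first.

\subsection{Growth of billiard orbits}

\begin{pr}\label{flat}
The geodesic flow on a compact flat surface with cone points has uniformly cubic growth.
\end{pr}

\begin{proof}
Fix $\delta>0$. Choose finitely many disjoint embedded flat discs of radius at most $1$ in the regular part of $M$, covering all but a proportion $\delta/2$ of the area. In the chart centered at one of these discs, write a unit vector with direction $\theta$ as $(se_\theta+be_\theta^\perp,\theta)$, where $e_\theta=(\cos\theta,\sin\theta)$. Put $c=-s$ for such vectors, and $c=0$ outside the discs. Then $\varphi_{c(x)}x=(be_\theta^\perp,\theta)$ lies over the same disc and is described by $(b,\theta)\in[-1,1]\times\R/2\pi\mathbb Z$.

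For $0<\ell<1$, let $X_T$ be the set of $x$ whose trajectory stays at distance more than $\ell/T$ from the cone points for $|t|\le T+1$. We bound its complement in the usual way. Sample the interval $[-T-1,T+1]$ at $O(T^2/\ell)$ times with gaps at most $\ell/T$. If $x\notin X_T$, then at one of these times the trajectory is within $2\ell/T$ of a cone point. This neighborhood has area $O(\ell^2/T^2)$, so invariance of $\mu$ gives $\mu(X\setminus X_T)=O(\ell)$. Fix $\ell$ so that this measure is at most $\delta/2$ for all large $T$.

For each disc, divide the range of $(b,\theta)$ into rectangles with sides at most $\ell/(4T)$ and $\ell/(8T^2)$. There are at most $CT^3$ rectangles in total, with $C$ independent of $T$. In each rectangle keep the vectors whose trajectory stays at distance more than $\ell/T$ from the cone points for $0\le t\le T$. These sets form $\mathcal A_T$. If $x\in X_T$ lies over a disc, then $\varphi_{c(x)}x$ belongs to one of them, which proves (i).

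Let $x_1,x_2\in A\in\mathcal A_T$. Develop the trajectory of $x_1$ on $[0,T]$ into the plane. The Euclidean $\ell/T$-neighborhood of the resulting segment immerses isometrically into the regular part of $M$. For $0\le t\le T$, the points $b_ie_{\theta_i}^\perp+te_{\theta_i}$, $i=1,2$, are at distance at most
$$
|b_1-b_2|+(1+T)|\theta_1-\theta_2|\le\frac{\ell}{2T}.
$$
Hence the second segment lies in this neighborhood and is mapped onto the trajectory of $x_2$. Therefore $d(\varphi_tx_1,\varphi_tx_2)\le\ell/T$ on $[0,T]$, which proves (ii).
\end{proof}

\begin{pr}\label{disc}
The transformations listed in Corollary~\ref{maps} have uniformly cubic growth.
\end{pr}

\begin{proof}
Each of these maps $S$ preserves normalized Lebesgue measure in suitable coordinates. Each has a singular set $Z$, containing the boundary of the phase space, whose $\varepsilon$-neighborhood has measure $O(\varepsilon)$. Thus, outside a set of measure $O(\ell)$, the points $w,Sw,\dots,S^Tw$ are at distance more than $\ell/T$ from $Z$. Fix $\ell$ so that this exceptional set has measure at most $\delta$.

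For a piecewise isometry in dimension $k\le3$, divide the remaining points among $O(T^k)$ cubes of diameter less than $\ell/T$. By induction, two points of the same cube visit the same pieces, and keep their distance, up to time $T$.

The other two maps act in coordinates $(b,\theta)$. The triangle map is
$$
(b,\theta)\mapsto(b+\theta',\theta'),\qquad \theta'=\theta+\omega_1\operatorname{sgn}b+\omega_2,
$$
on the torus $[-1,1)^2$. For the billiard map, describe a collision by its side and by the outgoing oriented line, with direction $\theta$ and signed distance $b$ from the origin. The invariant measure is proportional to $db\,d\theta$, and $Z$ consists of the lines through vertices.

In both cases there is a constant $L\ge1$ with the following property. If $d(w,w')<d(w,Z)$, then applying $S$ preserves $|\theta-\theta'|$ and increases $|b-b'|$ by at most $L|\theta-\theta'|$. For the billiard map this holds because reflection in a fixed side sends $(b,\theta)$ to $(-b+v\cdot e_\theta,\ \mathrm{const}-\theta)$ for a fixed vector $v$. Now use $O(T^3)$ rectangles with sides at most $\ell/(4T)$ and $\ell/(4LT^2)$. By induction, two non-exceptional points of the same rectangle stay within $\ell/T$ of each other up to time $T$.
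\end{proof}

\subsection{Shearing and joinings}\label{sec:shear}

Throughout this subsection $(\psi_t)$ is as in Section~\ref{sec:horo}. Put
$$
D\alpha(y)=\frac{d}{dq}\Big|_{q=1}\alpha(\gamma(q,0)y),\qquad \beta=2\alpha-D\alpha.
$$
Since $\nu$ is $G$-invariant, $\nu(D\alpha)=0$, and so $\nu(\beta)=2$.

\begin{lm}\label{shear}
There is a constant $C_\alpha$ with the following property. Let $z\in Y$, $\gamma=\gamma(q,r)$ and $t_*\ge2$, and suppose that $p:=|q-1|t_*+|r|t_*^2\le1$. Write $\tau(t)=\tau(z,t)$. Then there is a Lipschitz function $\Delta$ on $[0,t_*]$ such that
\begin{equation}\label{match}
\psi_{\tau(t)+\Delta(t)}\,\gamma z=\gamma_t\,\psi_{\tau(t)}z,\qquad |\Delta'(t)|\le C_\alpha p/t_*.
\end{equation}
If, moreover, $\big|\int_0^v(\beta(u_sz)-2)\,ds\big|\le\eta v+C_1$ for all $v\ge0$, then
\begin{equation}\label{poly}
|\Delta(t)-P(t)|\le p\Big(2\eta+\frac{2C_1+C_\alpha}{t_*}\Big),\qquad P(t):=-2(q-1)t+rt^2.
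\end{equation}
\end{lm}

\begin{proof}
Let $e_t=q_t-1$. On $[0,t_*]$ we have $|e_t|\le p/t_*\le1/2$, and $|r|\le p/t_*^2$. Define $\Delta(t)=\tau(\gamma z,\chi(t))-\tau(z,t)$. The identity in \eqref{match} follows from \eqref{comm}. Changing variables, we get
$$
\Delta(t)=\int_0^t\big(\alpha(\gamma_su_sz)\,q_s^{-2}-\alpha(u_sz)\big)\,ds.
$$
By Taylor's formula the integrand equals $-e_s\beta(u_sz)+O(e_s^2+|r|)$, with a constant depending only on $\alpha$. This gives the bound on $\Delta'$. It also shows that the error term contributes $O(p/t_*)$ to $\Delta(t)$.

Next, $P(t)=-2\int_0^te_s\,ds$. With $I(v)=\int_0^v(\beta(u_sz)-2)\,ds$, integration by parts gives
$$
\Big|\int_0^te_s(\beta(u_sz)-2)\,ds\Big|=\Big|e_tI(t)+r\int_0^tI(s)\,ds\Big|\le2p\Big(\eta+\frac{C_1}{t_*}\Big).
$$
This proves \eqref{poly}.
\end{proof}

The next proposition says that, in a nontrivial joining, generic points with synchronized first coordinates cannot slide in the second coordinate.

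\begin{pr}\label{noslide}
Let $\lambda$ be an ergodic joining of a flow $(X,\mu,\varphi_t)$ with $(Y,\nu_\alpha,\psi_t)$, and assume that $\lambda\ne\mu\otimes\nu_\alpha$. There is $c_0\in(0,1)$ such that for all $R\ge1$, $\delta>0$ and $0<p\le c_0$ one can find a Borel set $K\subset X\times Y$ with $\lambda(K)>1-\delta$, a neighborhood $W$ of the identity in $B$, and $\varepsilon>0$ with the following property. Suppose that
\begin{enumerate}[(a)]
\item $(x,z)\in K$ and $(x',\gamma z)\in K$, where $\gamma=\gamma(q,r)\in W$;
\item $|c|,|c'|\le R$, $|c-c'|\le c_0$ and $T\ge2R$;
\item $d(\varphi_{t+c}x,\varphi_{t+c'}x')<\varepsilon$ for all $0\le t\le T$.
\end{enumerate}
Then $\gamma$ belongs to
$$
D(T,p):=\{\gamma(q,r):\ |q-1|T_1+|r|T_1^2\le p\},\qquad T_1:=\frac{T}{2a_+}.
$$
\end{pr}

\begin{proof}
We use test functions $F(x,y)=f(x)h(y)$, where $f$ is Lipschitz, $h\in C(\overline Y)$ and $|f|,|h|\le1$. They determine finite measures on $X\times Y$. Write $F^s(x,y)=F(x,\psi_sy)$. By \eqref{uc}, the map $s\mapsto F^s$ is uniformly continuous for the supremum norm. Hence
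$$
H=\{s\in\R:(\mathrm{id}\times\psi_s)_*\lambda=\lambda\}
$$
is a closed subgroup of $\R$. If $H=\R$, then averaging $\lambda(F^s)=\lambda(F)$ over $s$ and using ergodicity of $(\psi_t)$ gives $\lambda(F)=\mu(f)\nu_\alpha(h)$, which we have excluded. So we can choose $c_0\in(0,1)$ with $H\cap[-4c_0,4c_0]=\{0\}$.

\medskip\noindent\emph{Choice of constants.}
Fix $R,\delta,p$. By compactness there are test functions $F_1,\dots,F_n$ and $\vartheta>0$ such that
\begin{equation}\label{sep}
\max_j|\lambda(F_j^s)-\lambda(F_j)|>4\vartheta\qquad\text{whenever}\quad p/100\le|s|\le4c_0.
\end{equation}
Choose $\kappa\in(0,1/4)$ such that $\|F_j^s-F_j^{s'}\|_\infty\le\vartheta$ for all $j$ whenever $|s-s'|\le C_\alpha\kappa p$. Then fix
$$
0<\eta<\min\Big\{\frac1{1000},\ \frac{\vartheta\kappa a_-}{4a_+}\Big\}.
$$
The family $\{F_j^s:j\le n,\ |s|\le4c_0\}$ is totally bounded in the supremum norm. By the ergodic theorem and Egorov's theorem, there are a set $K$ with $\lambda(K)>1-\delta$ and a constant $C_1$ such that
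\begin{align}
\Big|\int_0^vF_j^s(\varphi_wx,\psi_wz)\,dw-v\lambda(F_j^s)\Big|&\le\eta v+C_1,\label{eg1}\\
\Big|\int_0^v(\beta(u_wz)-2)\,dw\Big|&\le\eta v+C_1\label{eg2}
\end{align}
for all $(x,z)\in K$, $v\ge0$, $j\le n$ and $|s|\le4c_0$. Let $\varepsilon$ be so small that each $f_j$ varies by at most $\vartheta/2$ on pairs at distance less than $\varepsilon$.

Assume (a)--(c), and suppose that $\gamma\notin D(T,p)$. Then there is $t_*<T_1$ with $|q-1|t_*+|r|t_*^2=p$. By taking $W$ small we can make $t_*$ as large as we wish, in terms of the constants chosen so far. We will do so finitely many times without further comment. Apply Lemma~\ref{shear} and put
$$
s(t)=\Delta(t)+c-c'.
$$
By \eqref{poly} and \eqref{eg2}, $|\Delta-P|\le p/200$ on $[0,t_*]$.

\medskip\noindent\emph{A time at which the shift is not small.}
Write $A_1=(q-1)t_*$ and $A_2=rt_*^2$, so that $|A_1|+|A_2|=p$. The two increments of $P$ between the times $t_*/4$, $t_*/2$ and $3t_*/4$ are
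$$
-\tfrac12A_1+\tfrac3{16}A_2\qquad\text{and}\qquad-\tfrac12A_1+\tfrac5{16}A_2.
$$
If both are at most $d_0$ in absolute value, then $|A_2|\le16d_0$ and $|A_1|\le8d_0$. So one of them is at least $p/24$ in absolute value. Since $1/24-1/100>1/50$, at one of the three times, say $t_1$, the number $s_1=s(t_1)$ satisfies $|s_1|\ge p/100$. Also $|P|\le2p$ on $[0,t_*]$, so $|s_1|\le c_0+3p\le4c_0$.

\medskip\noindent\emph{Comparison of ergodic averages.}
Let $t\in[t_1,t_1+\kappa t_*]$, and put $\sigma=\tau(t)$ and $\sigma'=\sigma+c'-c$. We have $R\le\sigma\le a_+t_*\le T/2$, so $0\le\sigma-c\le T$. By (c), $d(\varphi_\sigma x,\varphi_{\sigma'}x')<\varepsilon$. By \eqref{match},
$$
\psi_{s(t)}\psi_{\sigma'}\gamma z=\gamma_t\psi_\sigma z,\qquad |s(t)-s_1|\le C_\alpha\kappa p.
$$
The matrix $\gamma_t$ is within $O(1/t_*)$ of the identity. Using \eqref{uc} and the choices of $\varepsilon$ and $\kappa$, we obtain for every $j$
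\begin{equation}\label{close}
\big|F_j^{s_1}(\varphi_{\sigma'}x',\psi_{\sigma'}\gamma z)-F_j(\varphi_\sigma x,\psi_\sigma z)\big|\le2\vartheta.
\end{equation}
As $t$ varies, $\sigma$ and $\sigma'$ run over two intervals of the same length, at least $a_-\kappa t_*$, contained in $[0,a_+t_*+1]$. By \eqref{eg1}, the averages of the two terms in \eqref{close} over these intervals differ from $\lambda(F_j^{s_1})$ and $\lambda(F_j)$, respectively, by at most
$$
\frac{2\big(\eta(a_+t_*+1)+C_1\big)}{a_-\kappa t_*}\le\vartheta.
$$
Hence $|\lambda(F_j^{s_1})-\lambda(F_j)|\le4\vartheta$ for every $j$. This contradicts \eqref{sep}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{crit}}

The main step is the following statement about ergodic flows.

\begin{pr}\label{count}
Let $(X,\mu,\varphi_t)$ be ergodic. Suppose that $C$, $c$ and $\mathcal A_T$ are as in Definition~\ref{def:cubic}, with (i) replaced by the weaker condition $\limsup_{T\to\infty}\mu(E_T)>0$. Then $(\varphi_t)$ is disjoint from every smooth time change of every horocycle flow.
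\end{pr}

\begin{proof}
Both flows are ergodic, so almost every ergodic component of a joining is a joining. It is therefore enough to rule out an ergodic joining $\lambda\ne\mu\otimes\nu_\alpha$. Suppose that one exists, and let $c_0$ be given by Proposition~\ref{noslide}.

Put $R=1+\sup|c|$ and $\pi(x)=\varphi_{c(x)}x$. Divide $[-R,R]$ into finitely many intervals of length at most $c_0$. For one of them, say $J$, the set $X_0=c^{-1}(J)$ satisfies
\begin{equation}\label{mass}
\mu(E_T\cap X_0)\ge4\delta\qquad\text{for arbitrarily large }T,
\end{equation}
with some fixed $\delta>0$.

Fix a compact neighborhood $V$ of the identity in $B$. On $X\times Y\times V$, with coordinates $(x,z,g)$, consider the probability measure $\PP=\lambda\otimes m|_V/m(V)$. Define
$$
y=g^{-1}z,\qquad \omega=(\pi(x),y)\in X\times Y.
$$
The variable $z$ is independent of $g$ and has law $\nu_\alpha\le a_+\nu$, and every $g$ preserves $\nu$. Hence
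\begin{equation}\label{dom}
\text{the law of }(g,y)\text{ is at most }\ \frac{a_+}{m(V)}\;m\otimes\nu.
\end{equation}
If two triples $(x,z,g)$ and $(x',z',g')$ have the same $y$, then $z'=g'g^{-1}z$.

\medskip\noindent\textbf{Step 1.} \emph{Given $\omega$, there are boundedly many choices for $g$.}
Apply Proposition~\ref{noslide} with $R$, $\delta$ and $p=c_0$. This gives a set $K_1$ and a neighborhood $W_1$. Partition $V$ into Borel sets $V_1,\dots,V_k$ with $V_jV_j^{-1}\subset W_1$, and let
$$
\Omega_j=\{(x,z,g):\ x\in X_0,\ (x,z)\in K_1,\ g\in V_j\}.
$$
Take two points of $\Omega_j$ with the same $\omega$. Since $\pi(x)=\pi(x')$, conditions (a)--(c) hold for every $T\ge2R$, with $\gamma=g'g^{-1}$, $c=c(x)$ and $c'=c(x')$. The sets $D(T,c_0)$ shrink to the identity as $T\to\infty$, so $g=g'$.

Thus $g$ is determined by $\omega$ on $\Omega_j$. Disintegrating $\PP|_{\Omega_j}$ over $\omega$, we obtain Borel maps $g_j\colon X\times Y\to V$ such that
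\begin{equation}\label{atoms}
g=g_j(\omega)\qquad\PP\text{-almost everywhere on }\Omega_j.
\end{equation}
By Luzin's theorem there is a compact set $\mathcal C\subset X\times Y$ with $\PP(\omega\in\mathcal C)>1-\delta$ on which $g_1,\dots,g_k$ are continuous. The number $k$ and the set $\mathcal C$ are fixed from now on.

\medskip\noindent\textbf{Step 2.} \emph{Each bundle confines $g$ to $k$ small sets.}
Let $0<p\le c_0$ be arbitrary. Apply Proposition~\ref{noslide} again, with $R$, $\delta$ and this $p$, to get $K_2$, $W_2$ and $\varepsilon_2$. By uniform continuity on $\mathcal C$, there is $0<\varepsilon\le\varepsilon_2$ such that, for all $j$,
\begin{equation}\label{luz}
(\xi,y),(\xi',y)\in\mathcal C,\ d(\xi,\xi')<\varepsilon\quad\Longrightarrow\quad g_j(\xi',y)\,g_j(\xi,y)^{-1}\in W_2.
\end{equation}
Take $T\ge2R$ satisfying \eqref{mass}, and so large that $\diam(\varphi_tA)<\varepsilon$ for all $A\in\mathcal A_T$ and $0\le t\le T$. For $A\in\mathcal A_T$ and $j\le k$, let $\Omega_{A,j}$ be the set of triples in $\Omega_j$ such that
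$$
\pi(x)\in A,\qquad (x,z)\in K_2,\qquad \omega\in\mathcal C,\qquad g=g_j(\omega).
$$
Each of $K_1$, $K_2$ and $\mathcal C$ excludes probability less than $\delta$. So \eqref{mass} and \eqref{atoms} give
\begin{equation}\label{lower}
\sum_{A\in\mathcal A_T}\sum_{j=1}^k\PP(\Omega_{A,j})\ge\delta.
\end{equation}

Take two points of $\Omega_{A,j}$ with the same $y$. Both $\pi(x)$ and $\pi(x')$ lie in $A$, so (c) holds, and $g'g^{-1}\in W_2$ by \eqref{luz}. Proposition~\ref{noslide} gives $g'\in D(T,p)\,g$. In other words, for each $y$, all values of $g$ that occur in $\Omega_{A,j}$ lie in a single right translate of $D(T,p)$.

The image of $\Omega_{A,j}$ under $(g,y)$ is analytic, hence measurable. By \eqref{dom}, Fubini's theorem and right invariance of $m$,
$$
\PP(\Omega_{A,j})\le\frac{a_+}{m(V)}\,m(D(T,p))\le C_2\,\frac{p^2}{T^3},
$$
where $C_2$ depends only on $\alpha$ and $V$. There are at most $kCT^3$ pairs $(A,j)$, so \eqref{lower} yields
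$$
\delta\le kCC_2\,p^2.
$$
None of $\delta,k,C,C_2$ depends on $p$. For small $p$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\mu=\int\mu_\zeta\,d\zeta$ be the ergodic decomposition. Fix $\delta>0$ and take the sets $E_T$ from Definition~\ref{def:cubic}, for integer $T$. By Fatou's lemma,
$$
\int\liminf_{T\to\infty}\mu_\zeta(X\setminus E_T)\,d\zeta\le\delta.
$$
So $\limsup_T\mu_\zeta(E_T)>0$ for all $\zeta$ outside a set of measure at most $\delta$. Since $\delta$ is arbitrary, Proposition~\ref{count} applies to almost every $\mu_\zeta$. The exceptional set was defined without reference to $(\psi_t)$.

Now let $\lambda$ be any joining of $\mu$ and $\nu_\alpha$. Disintegrate it over the ergodic components of the first coordinate, $\lambda=\int\lambda_\zeta\,d\zeta$. Each $\lambda_\zeta$ is invariant and has first marginal $\mu_\zeta$. The second marginals are invariant and average to the ergodic measure $\nu_\alpha$, so almost all of them equal $\nu_\alpha$. Hence $\lambda_\zeta=\mu_\zeta\otimes\nu_\alpha$ almost surely, and $\lambda=\mu\otimes\nu_\alpha$.
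\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For flat surfaces, combine Proposition~\ref{flat} with Theorem~\ref{crit}. The billiard flow is a factor of the geodesic flow on the double of the polygon, and its ergodic components are factors of the ergodic components of that flow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maps}]
Let $S$ be one of the maps, acting on $(\Sigma,\mu)$. Let $(\varphi_s)$ be its suspension with constant roof $t$, on $\Sigma\times[0,t)$ with the product metric. By Proposition~\ref{disc} this flow has uniformly cubic growth: take $c(w,s)=-s$ and place the sets of $\mathcal A_T$ in the base.

If $\lambda$ is a joining of $S$ and $\psi_t$, then $\frac1t\int_0^t(\varphi_s\times\psi_s)_*\lambda\,ds$ is a joining of the two flows. By Theorem~\ref{crit} it is the product measure. Conditioning on the height $s$ gives $(\mathrm{id}\times\psi_s)_*\lambda=\mu\otimes\nu_\alpha$ for almost every $s$. Thus $\lambda=\mu\otimes\nu_\alpha$.
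\end{proof}

\section{Concluding remarks}

Theorem~\ref{main} gives an orthogonality statement that holds along every horocycle.

\begin{co}
Let $f$ be a continuous function on a closed polygon, regarded as a function on the phase space of the billiard flow $(\varphi_t)$. For almost every $x$ the following holds. For every compact quotient $Y=G/\Gamma$, every $y\in Y$ and every $h\in C(Y)$ of zero mean,
$$
\frac1T\int_0^Tf(\varphi_tx)\,h(u_ty)\,dt\longrightarrow0.
$$
\end{co}

\begin{proof}
The functions $t\mapsto f(\varphi_tx)$ are uniformly bounded and uniformly equicontinuous. They therefore lie in a compact shift-invariant subset $\mathcal X$ of $C(\R)$, with the topology of locally uniform convergence. For almost every $x$, the corresponding point of $\mathcal X$ is generic for a factor of an ergodic component to which Theorem~\ref{main} applies. The horocycle flow on $Y$ is uniquely ergodic \cite{Fu73}. So every limit of the empirical measures on $\mathcal X\times Y$ is a joining of this factor with the horocycle flow, and hence is the product measure.
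\end{proof}

The uniformity in Definition~\ref{def:cubic} cannot be dropped. On a compact quotient of $G$, formula \eqref{comm} shows that $O(\varepsilon^{-2}T^3)$ sets in a finite union of transversals suffice to follow all horocycles of length $T$ to within $\varepsilon$. Yet the horocycle flow is not disjoint from itself.

Our argument uses only an upper bound on the growth of billiard orbits. It does not decide whether the flows in two different irrational polygons can be isomorphic, or whether they are mixing. It also does not cover polyhedra in dimension $n\ge3$, where the analogous count gives $T^{3(n-1)}$ bundles.

\end{document}
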